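# Separable hyperplanes, finite stature, and virtual specialness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact nonpositively curved cube complex is virtually special if and only if its hyperplane subgroups are separable. It is equivalent to ask that they have finite stature, or that their intersections satisfy the descending chain condition. No hyperbolicity is assumed. This settles a problem going back to Haglund and Wise, and two conjectures of Huang and Wise. The main tool is a Dehn filling theorem that kills a factor of a product region and cocompactly cubulates the quotient.

## 1. Introduction

Let $G$ act geometrically (properly and cocompactly) on a CAT(0) cube complex $X$. The action is *virtually special* if a finite-index subgroup acts freely with special quotient [HW1]. Agol [Ag] proved that this always holds when $G$ is hyperbolic. It fails for irreducible lattices in products of trees, which can be simple [BM]. Genevois [Ge1] introduced cyclic hyperbolicity with the aim of excluding such behaviour by forbidding products of two bushy trees. We determine exactly what has to be excluded.

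Following Huang and Wise, $G$ has *finite stature* with respect to a family of subgroups if, for each member $H$, there are finitely many $H$-conjugacy classes of infinite subgroups $H\cap H'$, where $H'$ is an intersection of conjugates of members.

**Theorem A.** *Let $G$ act geometrically on a CAT(0) cube complex $X$. The following are equivalent.*

1. *The action is virtually special.*
2. *Every hyperplane stabiliser is separable in $G$.*
3. *For some finite-index $G_0\le G$, distinct edges issuing from the same vertex never point into halfspaces in the same $G_0$-orbit.*
4. *$G$ has finite stature with respect to its hyperplane stabilisers.*
5. *For every sequence of hyperplanes $(h_n)$, the chain $\operatorname{Stab}(h_1)\cap\dots\cap\operatorname{Stab}(h_n)$ is eventually constant.*

The implication (2)⇒(1) is recorded in [HuW] as an open problem going back to [HW1]. The equivalence (1)⇔(4) is conjectured in [HuW]. By (3)⇒(1), every compact *weakly special* complex (one with no self-intersecting or self-osculating hyperplane) is virtually special. This was also open [Sh].

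We deduce the combination conjecture of [HuW], whose "only if" direction is proved there.

**Theorem B.** *Let $M$ be a compact cube complex that splits as a graph of virtually special cube complexes, with locally isometric attaching maps. Then $M$ is virtually special if and only if $\pi_1M$ has finite stature with respect to its vertex groups.*

Li [Li1] showed that cyclonormal edge groups give finite stature, so his conjecture that such complexes are virtually special follows.

A finite set $A$ of hyperplanes determines a convex *product region* $F\times F^\perp$, where $F$ is crossed by exactly the hyperplanes transverse to all of $A$. We say that $X$ *has a factor system* if these regions form a locally finite family [BHS, HS]. Their stabilisers then act geometrically on them. Such a lattice in a product is *reducible* if the kernel of its action on each factor is cocompact on the other.

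**Theorem C.** *Let $G$ act geometrically on a CAT(0) cube complex $X$ with a factor system.*

*(a) The action is virtually special if and only if the stabiliser of every product region is reducible.*

*(b) The action is virtually special if $X$ contains no convex product of two complexes of exponential growth.*

*The hypotheses on $X$ in (b) hold if $X$ covers some compact special complex whose fundamental group contains no $\mathbb F_2\times\mathbb F_2$.*

These last groups are the cyclically hyperbolic special groups of [Ge1]. Thus every uniform lattice on one of their universal covers is virtually special.

**Previous results.** For hyperbolic groups, (2)⇒(1) is due to Haglund and Wise [HW2], and Agol showed that (1) always holds. Groves–Manning [GM] and Oregón-Reyes [OR] extended Agol's theorem to relatively hyperbolic groups with compatibly virtually special peripheral subgroups. Huang and Wise [HuW] proved Theorem B for hyperbolic vertex groups. Li [Li2] treated graphs with locally constant vertex spaces. For arbitrary complexes, the known criterion required separability of double cosets of hyperplane subgroups [HW1].

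**Method.** Condition (5) lets us kill a deep finite-index subgroup of a minimal factor of a product region. We show that the quotient is cocompactly cubulated, satisfies (5), and is simpler. After finitely many steps it is hyperbolic, and Agol's theorem gives residual finiteness. Applying this to an extension of $G$ gives virtual specialness.

Several ideas come from elsewhere. Lemma 2.1 is close to [HS]. Successive filling and polygon lifting were used for mapping class groups in [DHS, BHMS]. Lemma 4.2 combines the windmills of [DGO, Da] with ping-pong as in [CLM]. Joining hyperplanes into walls using mod 2 covers is due to Wise [Wi]. Section 6 uses a variant of the doubling trick of [LN].

## 2. The chain condition

Points are vertices and $d$ is the combinatorial metric. Write $\mathcal H(Y)$ for the set of hyperplanes separating two points of $Y$, and $\mathcal N(h)$ for the carrier of $h$.

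For a set $A$ of hyperplanes, $A^\perp$ is the set of hyperplanes transverse to every member of $A$. The subgroup $G_A$ consists of the elements preserving both halfspaces of every member. Put $G_E=G_{\mathcal H(E)}$ for a convex subcomplex $E$. An element stabilising every member of $A$ can invert only those transverse to all the others, so
$$\Big[\bigcap_{h\in A}\operatorname{Stab}(h):G_A\Big]\le 2^{\dim X}.\tag{2.1}$$

We use the following standard facts; see [Sa, BHS, HS, Fi, Ge2].

- Convex subcomplexes have the Helly property, and disjoint ones are separated by a hyperplane. Two with a common vertex are nested exactly when their hyperplane sets are.
- The gate projection $\mathfrak g_Y(Y')$ is convex, has hyperplane set $\mathcal H(Y)\cap\mathcal H(Y')$, and lies at constant distance from $Y'$. If $H,H'\le G$ act cocompactly on $Y,Y'$, then $H\cap H'$ acts cocompactly on it.
- The parallel copies of a convex $E$ fill a convex product $E\times E^\perp$, with $\mathcal H(E^\perp)=\mathcal H(E)^\perp$. The copy $E_x^\perp$ of $E^\perp$ through $x\in E$ is $G_E$-invariant.
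- If boundedly many hyperplanes are transverse to any two disjoint hyperplanes, then $X$ is hyperbolic.

Call $U$ *closed* if $U=\mathcal H(E)^\perp$ for a convex $E$. Then $U^\perp$ is closed and $U^{\perp\perp}=U$. There is a convex product $P_U=F_U\times F_{U^\perp}$ with $\mathcal H(F_U)=U$. Its fibres $F_U\times\{\ast\}$, the *copies* of $F_U$, are all the convex subcomplexes with hyperplane set $U$. For finite $A$, iterated gate projection shows that $A^\perp$ is closed and that $G_A$ acts geometrically on a copy of $F_{A^\perp}$.

Call $(G,X)$ *Noetherian* if $G_{E_n}$ is eventually constant for every increasing sequence of finite convex subcomplexes $E_n$.

**Lemma 2.1.** *Suppose $(G,X)$ is Noetherian.*

*(a) For closed $U$, the group $G_{U^\perp}$ acts geometrically on $F_U$.*

*(b) Each vertex lies in $P_U$ for finitely many closed $U$. Hence there are finitely many orbits of closed sets, and $\operatorname{Stab}(U)$ is cocompact on $P_U$.*

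*(c) Chains of closed sets have bounded length. Every set $A$ of hyperplanes has a finite subset $A_0$ with $A_0^\perp=A^\perp$ and $G_{A_0}=G_A$. Moreover $G_{A^{\perp\perp}}$ has finite index in $G_A$.*

*Proof.* (a) Exhaust a convex $E$ by finite convex $E_n\ni x$. For large $n$, the group $G_E=G_{E_n}$ acts cocompactly on each term of the decreasing sequence $(E_n)^\perp_x$, so this sequence stabilises. Thus $\mathcal H(E)^\perp=\mathcal H(E_n)^\perp$ for large $n$, and $G_E$ is cocompact on $E^\perp$. Take $E$ to be a copy of $F_{U^\perp}$.

(b) Otherwise there are distinct closed sets $U_n$ whose copies $F_n\ni x$ converge on finite balls to a convex $F$. Put $V=\mathcal H(F)^\perp$. By the proof of (a), $V=\mathcal H(E)^\perp$ for a finite convex $E\subset F$. For large $n$ we have $E\subset F_n$, so $U_n^\perp\subset V$ and $U_n\supset V^\perp\supset\mathcal H(F)$. The copy of $F_{V^\perp}$ through $x$ lies between $F$ and all these $F_n$, so it equals $F$.

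Now $G_V$ is cocompact on $F$ and preserves $F_n$. If $F_n\ne F$, then $F_n\setminus F$ contains a vertex adjacent to $F$, hence one within a fixed distance of $x$. This contradicts convergence.

(c) Gate projection gives nested copies for any finite chain of closed sets, so (b) bounds its length. Exhaust $A$ by finite sets $A_n$. Then $A_n^\perp$ stabilises at $U=A^\perp$. For large $n$ we have $G_{U^\perp}\le G_A\le G_{A_n}$, and the outer groups act geometrically on $F_U$. So the index is finite and $G_{A_n}$ stabilises. ∎

By (c) and (2.1), being Noetherian is equivalent to condition (5).

**Lemma 2.2.** *Label oriented edges so that parallel ones have equal labels and distinct ones with a common origin have distinct labels. Let $E\ni x$ be convex. If $g$ preserves the label of each oriented edge of $E$ and $gx\in E_x^\perp$, then $g\in G_E$.*

*Proof.* The map $g|_E$ and the parallel transport of $E$ to its copy through $gx$ preserve labels and agree at $x$. So they coincide. ∎

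**Lemma 2.3** (cf. [Li1]). *If $H\le G$ acts cocompactly on a convex subcomplex and $gHg^{-1}\le H$, then $gHg^{-1}=H$.*

*Proof.* Take a minimal such subcomplex $F$. Minimality gives $\mathfrak g_{gF}(F)=gF$, so $f=\mathfrak g_F\circ g$ is an isometric embedding $F\to F$. It is equivariant for $H\to gHg^{-1}$. Choose $a<b$ with $f^ax$ and $f^bx$ in one $H$-orbit. Balls of equal radius about these points have equal size, so $f^{b-a}$, and hence $f$, is onto. Thus $H$ and $gHg^{-1}$ have the same covolume on $F$. ∎

**Proof of (1)⇒(2)⇒(3)⇒(5)⇔(4).** The implication (1)⇒(2) is in [HW1]. For (2)⇒(3), there are finitely many orbits of pairs of distinct hyperplanes adjacent to a common vertex. Separability gives a finite-index normal subgroup identifying no such pair.

Assume (3), and let $m$ be the number of $G_0$-orbits of vertices. Label oriented edges by $G_0$-orbits of halfspaces. Lemma 2.2, applied to the parallel copies of any convex $E\ni x$, shows that
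$$G_0\cap G_E\text{ has at most }m\text{ orbits of vertices on }E_x^\perp.\tag{2.2}$$
So this group is generated by elements moving $x$ by at most $2m$. There are finitely many such groups, and $G_0\cap G_E$ has finite index in $G_E$. Hence (5) holds.

Assume (4). A strictly descending infinite chain of finite intersections of hyperplane stabilisers would have two conjugate terms. Each term is cocompact on a convex subcomplex of the form $F_U\times\text{cube}$, so this contradicts Lemma 2.3. Hence (5) holds.

Assume (5). Let $H=\bigcap_{h\in A}\operatorname{Stab}(h)$, $h_0\in A$ and $U=A^\perp$. By Lemma 2.1, $\operatorname{Stab}(U)/G_{U^\perp}$ acts geometrically on $F_{U^\perp}$. Its finite subgroup $H/G_{U^\perp}$ fixes a point of the hyperplane $h_0$, so it stabilises a midcube of $h_0$. There are finitely many orbits of closed sets, and of midcubes in each $F_{U^\perp}$. So there are finitely many $G$-orbits of pairs $(h_0,H)$, which gives (4). ∎

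It remains to prove (5)⇒(1).

## 3. Finite covers with many walls

**Lemma 3.1.** *Let $H$ act faithfully and geometrically on a hyperbolic CAT(0) cube complex $F$. Let $T\le H$ have finite index, and let $r\ge0$ be an integer. There is $r'$ with the following property. For every $L$ there are a finite-index normal subgroup $K$ of $H$ contained in $T$, and an $H$-invariant partition of $\mathcal H(F)$ into finitely many classes, called colours, such that:*

*(a) Nontrivial elements of $K$ move every vertex by at least $L$. Distinct hyperplanes of one colour have carriers at least $L$ apart.*

*(b) $K$ preserves each colour. For $k\in K$, a path from $x$ to $kx$ crosses each colour an even number of times.*

*(c) If $d(Kx,y)>r'$, then a path from $x$ to $y$ crosses an odd number of times some colour all of whose carriers are at distance $>r$ from both $x$ and $y$.*

*Proof.* By [Ag] and [HW1, Proposition 3.10], there is a finite-index normal subgroup $H_0$ of $H$, contained in $T$ and acting freely, with the following property. Distinct hyperplanes adjacent to a common vertex lie in distinct $H_0$-orbits, and they are transverse whenever their orbits contain transverse hyperplanes.

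Let $\Gamma$ be the crossing graph of these orbits, with vertices $1,\dots,m$. Let $\Lambda$ be its right-angled Coxeter group and $\Sigma$ the Davis complex, with vertex set $\Lambda$. Reading labels along paths embeds $F$ convexly in $\Sigma$. This is equivariant for an embedding $H\le\Lambda\rtimes\operatorname{Aut}\Gamma$ with $H_0\le\Lambda$. The hyperplanes of $\Sigma$ labelled $s$ are dual to a tree $T_s$ with vertex set $\Lambda/\Lambda_s$, where $\Lambda_s$ is generated by the other generators.

Set $r'=4m(r+1)$. Let $V$ be the intersection of the kernels of all homomorphisms $\Lambda\to\operatorname{Sym}(n)$. It has finite index and is mapped into itself by every endomorphism of $\Lambda$. Subgroups of $\Lambda$ acting cocompactly on convex subcomplexes are separable [Ha]. This applies to the trivial group, the hyperplane stabilisers, the $\Lambda_s$, and $H_0$. So for large $n$:

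- (i) $V$ has no inversions and satisfies (a) on $\Sigma$, with $V$-orbits as colours.
- (ii) The image in $T_s$ of any ball of radius $r+1+r'$ embeds in $T_s/V$.
- (iii) If $v\in V$ and $d(vF,F)\le r'$, then $v\in H_0$.

For (iii), note that the elements $u\in\Lambda$ with $d(uF,F)\le r'$ form finitely many double cosets of $H_0$.

Colour hyperplanes by their $V$-orbits. The parities with which a path from $x$ to $vx$ crosses the colours do not depend on $x$, and define a homomorphism on $V$. Its kernel $V'$ is normal in $\Lambda\rtimes\operatorname{Aut}\Gamma$. Put $K=H_0\cap V'$. Then (a) and (b) hold.

For (c), suppose every odd colour has a dual edge in $B(x,r+1)$ or $B(y,r+1)$. In $T_s/V$, the edges corresponding to odd colours form a mod 2 chain whose boundary is the sum of the images of $x$ and $y$. So they contain a path joining these images, and the images of the two balls meet. Hence the image $w$ of $x^{-1}y$ in $\Lambda/V$ can be written $uqu'$, with $q$ in the image of $\Lambda_s$ and word lengths $|u|,|u'|\le r+1$.

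The retraction $\rho_s$ killing $s$ descends to $\Lambda/V$, fixes $q$, and does not increase length. Therefore
$$w=\alpha_s\,\rho_s(w)\,\beta_s,\qquad |\alpha_s|,|\beta_s|\le2(r+1).$$
Applying $\rho_1\cdots\rho_{s-1}$ gives
$$|\rho_1\cdots\rho_{s-1}(w)|\le|\rho_1\cdots\rho_s(w)|+4(r+1).$$
Since $\rho_1\cdots\rho_m$ is trivial, $|w|\le r'$. So $d(vx,y)\le r'$ for some $v\in V$, and $v\in H_0$ by (iii).

Every colour crossed an odd number of times between $x$ and $vx$ has a dual edge in $B(x,r+1+r')$. In each $T_s/V$ these colours form a mod 2 cycle, which lies in a tree by (ii). So there are none, and $v\in K$. Thus $d(Kx,y)\le r'$. ∎

## 4. Filling a minimal factor

Let $(G,X)$ be Noetherian. Call a finite nonempty set of hyperplanes *paired* if each member is disjoint from some other member. The family
$$\mathfrak F=\{A^\perp: A\text{ paired}\}$$
is closed under intersection. The *complexity* of $(G,X)$ is the number of infinite groups $G_A$, with $A$ paired, up to conjugacy and commensurability. It is finite by Lemma 2.1.

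**Theorem 4.1.** *Suppose $\mathfrak F$ has an infinite member, and let $1\ne g_0\in G$. There is a normal subgroup $N$ not containing $g_0$ such that $G/N$ has a Noetherian geometric action of smaller complexity on a CAT(0) cube complex.*

The proof occupies this section and the next.

### The subgroup $N$

Let $U^+=A_0^\perp$, with $A_0$ paired, be a minimal infinite member of $\mathfrak F$. Choose an integer $D\ge1$ such that finite closed sets have at most $D/2$ elements. Every member of $\mathfrak F$ either contains $U^+$ or meets it in at most $D/2$ hyperplanes.

Obtain $U$ from $U^+$ by removing the members transverse to all the others. There are at most $\dim X$ of these, and $U$ is closed. Each member of $U$ is disjoint from another, so $U^\perp\in\mathfrak F$ by Lemma 2.1(c). Minimality has three consequences.

- If $h\notin U\cup U^\perp$, then $|U\cap h^\perp|\le D$, since $A_0\cup\{h\}$ is paired.
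- If $gU\ne U$ and $gU\not\subset U^\perp$, then $|U\cap(gU\cup gU^\perp)|\le D$, since neither $gU^+$ nor $gU^\perp$ contains $U^+$.
- If $h,h'\in U$ are disjoint, then $|U\cap\{h,h'\}^\perp|\le D$. So $F_U$ is hyperbolic.

Write the distinct translates of $U$ as $U_i$, and call the indices $i$ *cones*. Let $F_i$ and $P_i$ be the corresponding complexes, and put $S_i=\operatorname{Stab}(U_i)$. Distinct cones are *orthogonal* if $U_j\subset U_i^\perp$, and *skew* otherwise. In either case they share at most $D$ hyperplanes.

Let $\pi_i:X\to F_i$ be the $S_i$-equivariant projection. For nonempty sets of vertices put
$$\|Y\|_i=|\mathcal H(Y)\cap U_i|,\qquad d_i(Y,Y')=\|Y\cup Y'\|_i.$$
Then $d_i$ satisfies the triangle inequality, and $d_i(x,y)$ is the distance from $\pi_ix$ to $\pi_iy$. We have:

- **(P1)** If $Y$ is convex and disjoint from $P_i$, then $\|Y\|_i\le D$.
- **(P2)** If $i,j$ are skew, then $\|P_j\|_i\le D$.
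- **(P3)** If $i,j$ are skew, then $\min\{d_i(x,P_j),d_j(x,P_i)\}\le2D$.

For (P1), consider a separating hyperplane. Property (P2) was shown above. For (P3), a Behrstock inequality, suppose $d_i(x,P_j)>D$. Then a hyperplane of $U_i$ separates $x$ from $P_j$. Its halfspace containing $x$ meets $P_i$, so (P1) and (P2) give $d_j(x,P_i)\le2D$.

Let $C\ge D$ bound the number of hyperplanes crossing a ball of radius $6D+2$. Any set of $d_i$-diameter at most $6D+2$ has $\|\cdot\|_i\le C$.

By Lemma 2.1, the image $H$ of $\operatorname{Stab}(U)$ in $\operatorname{Aut}F_U$ acts geometrically. By Agol's theorem, $G_{U^\perp}$ has a torsion-free characteristic subgroup $T$ of finite index. It embeds in $H$ with finite index. Apply Lemma 3.1 with $r=3D$ and
$$L>\max\{100C,\,2r'\}.$$
Regard $K$ as a subgroup of $T\le G$. It is normal in $\operatorname{Stab}(U)$. Translating gives subgroups $K_i\lhd S_i$ and colourings of the $U_i$. Define
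$$N=\langle K_i: i\text{ a cone}\rangle,\qquad \bar G=G/N.$$

The group $K_i$ fixes the halfspaces of $U_i^\perp$, and $d_i(x,kx)\ge L$ for $1\ne k\in K_i$. If $i,j$ are orthogonal, then $K_j$ acts trivially on $F_i$. In that case $K_i$ and $K_j$ normalise each other and intersect trivially, so they commute.

Let $d_i^\perp$ count separating hyperplanes in $U_i^\perp$. Then
$$d(x,y)\le d(x,P_i)+d_i(x,y)+d_i^\perp(x,y)+d(P_i,y).\tag{4.1}$$
Equality holds if $d_i(x,y)>D$, since by (P1) no hyperplane then separates both points from $P_i$. Replacing $x$ by a $K_i$-translate changes only the second term on the right. Consequently
$$1\ne k\in K_i\text{ and }d_i(kx,y)<L/2\quad\Longrightarrow\quad d(kx,y)<d(x,y).\tag{4.2}$$

### Shortening

**Lemma 4.2.** *For each vertex $o$ there is a function $\ell_o:N\to\mathbb N$ with the following property. Every $n\ne1$ admits a cone $i$ and $1\ne k\in K_i$ with*
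$$d_i(ko,no)\le3C,\qquad \ell_o(k^{-1}n)<\ell_o(n).$$

*Proof.* A *windmill* is a convex $\Omega\ni o$ with a set $J$ of cones, such that $N_J=\langle K_j:j\in J\rangle$ preserves both $\Omega$ and $J$, and $\|\Omega\|_i\le C$ for $i\notin J$. An example is $(\{o\},\emptyset)$.

Given a windmill, put $J'=\{i\notin J:P_i\cap\Omega\ne\emptyset\}$ and $R=N_{J'}$. The group $N_J$ normalises $R$. Measure length in $R$ using the generating set $\bigcup_{i\in J'}K_i$. Call $i$ *initial* for $u\in R$ if some shortest expression for $u$ starts in $K_i$.

*Claim 1. If $x\in\Omega$ and $i\in J'$ is not initial for $u$, then $d_i(\Omega,ux)\le3C$.*

Induct on length, the case $u=1$ being clear. Write $u=ku'$ with $k\in K_j$ and $u'$ shorter. Then $j\ne i$, and $j$ is not initial for $u'$. By induction,
$$d_j(k\Omega,ux)\le3C.\tag{4.3}$$
If $i,j$ are orthogonal, then $i$ is not initial for $u'$ and $\pi_i(ux)=\pi_i(u'x)$, so induction applies. If they are skew, take $y\in P_i\cap\Omega$. By (4.3), $d_j(y,ux)\ge L-3C$. So (P3) gives $d_i(ux,P_j)\le2D$. As $P_j$ meets $\Omega$, the claim follows.

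*Claim 2. If $m\notin R(J\cup J')$, then $R\Omega$ has $d_m$-diameter at most $6D$.*

Translate $m$ by $R$ so that $\Omega$ is closest to $P_m$ among its $R$-translates. It misses $P_m$, so $\|\Omega\|_m\le D$. We prove $d_m(\Omega,ux)\le3D$ for $x\in\Omega$ by induction, writing $u=ku'$ as above. If $j,m$ are orthogonal, then $\pi_m(ux)=\pi_m(u'x)$.

Suppose they are skew. If $d_j(ux,P_m)\le2D$, then (4.3) gives $d_j(k\Omega,P_m)\le5C$. By (4.2), $k\Omega$ is closer to $P_m$ than $\Omega$ is, a contradiction. So (P3) gives $d_m(ux,P_j)\le2D$. As $P_j$ meets $\Omega$, the claim follows.

By Claim 2, the convex hull of the 1-neighbourhood of $R\Omega$ forms a windmill with $R(J\cup J')$. Its group is $RN_J$. Iterating from $(\{o\},\emptyset)$ gives windmills that exhaust $X$, and whose groups exhaust $N$.

An element of $RN_J$ has the form $un'$ with $n'o\in\Omega$. By Claim 1 and induction on the number of iterations, every $n\in N$ can therefore be written $k_1\cdots k_t$ with $1\ne k_a\in K_{i_a}$ and
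$$d_{i_a}(o,k_{a+1}\cdots k_to)\le3C\quad\text{for all }a.$$
Let $\ell_o(n)$ be the least such $t$. ∎

In particular, nontrivial elements of $N$ move every vertex by at least $L-3C$. We take $L$ large enough that $g_0\notin N$. Let $Z=X^{(1)}/N$, and use bars for images in $Z$ and $\bar G$.

### Full subcomplexes

A pair $(x,y)$ is *minimal* if $d(x,y)\le d(nx,y)$ for all $n\in N$. Any two points of a geodesic joining a minimal pair form a minimal pair.

A convex $Y$ is *full* if it is preserved by
$$N[Y]=\langle K_i:\|Y\|_i>C\rangle.$$
Nonempty intersections of full subcomplexes are full. Each $P_j$ is full, by (P2). So is each copy of $F_V$ with $V\in\mathfrak F$. Indeed, $|V\cap U_i|>C$ forces $U_i\subset V$, and then $K_i\le G_{V^\perp}$.

**Lemma 4.3.** *If $Y$ is full, $x\in Y$, $y\in nY$ with $n\in N$, and $(x,y)$ is minimal, then $n\in N[Y]$.*

*Proof.* Induct on $\ell_x(n)$. Take $i,k$ from Lemma 4.2. If $\|nY\|_i\le C$, then $d_i(kx,y)\le4C$, and (4.2) contradicts minimality. So $n^{-1}kn\in N[Y]$, and we can replace $n$ by $k^{-1}n$. ∎

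**Lemma 4.4.** *If finitely many full subcomplexes have pairwise intersecting images in $Z$, then their images have a common vertex.*

*Proof.* We first lift polygons. Let $Y_1,\dots,Y_p$ be full, with $p\le3$. Suppose $x_{a-1},x_a\in Y_a$ and $x_p=nx_0$. If $n\ne1$, take $i,k$ from Lemma 4.2 at $x_0$. Since $d_i(x_0,x_p)>3C$, some $Y_a$ is $K_i$-invariant. Apply $k^{-1}$ to $x_a,\dots,x_p$ and to $Y_{a+1},\dots,Y_p$. This preserves the incidences and the images in $Z$, and lowers $\ell_{x_0}(n)$. So we can arrange $x_p=x_0$ without changing $x_0$ or $Y_1$.

The case $p=3$ and the Helly property in $X$ prove the lemma for three subcomplexes.

Now let $x_0\in Y_1\cap Y_2$. By the case $p=2$, any point of $\bar Y_1\cap\bar Y_2$ lifts to some $Y_1\cap n'Y_2$ with $x_0\in n'Y_2$. Lemma 4.3 gives $n'Y_2=Y_2$. So $\overline{Y_1\cap Y_2}=\bar Y_1\cap\bar Y_2$. The general case follows by induction, replacing two intersecting lifts by their intersection. ∎

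Write $H\lesssim H'$ if $H\cap H'$ has finite index in $H$. Call a subcomplex *cocompact* if its stabiliser acts cocompactly on it.

**Lemma 4.5.** *Let $Y,Y'$ be full and cocompact, and let $(x,y)\in Y\times Y'$ be minimal. Then*
$$Q:=\overline{\operatorname{Stab}Y}\cap\overline{\operatorname{Stab}Y'}\ \lesssim\ \overline{\operatorname{Stab}Y\cap\operatorname{Stab}Y'}.$$

*Proof.* Induct on $d(x,y)$. The set $I_0=\{i:d_i(x,y)>D\}$ is finite, because $D+1$ hyperplanes lie in at most one $U_i$.

Given $q\in Q$, choose lifts $a\in\operatorname{Stab}Y$ and $b\in\operatorname{Stab}Y'$ minimising $\ell_x(n)$, where $n=ba^{-1}$. Suppose $n\ne1$, and take $i,k$ from Lemma 4.2. If $K_i$ preserved $Y'$, we could replace $b$ by $k^{-1}b$. If it preserved $nY$, we could replace $a$ by $n^{-1}kna$. Either change replaces $n$ by $k^{-1}n$. Hence $\|Y'\|_i,\|nY\|_i\le C$. Since $bx,nx\in nY$, we get
$$d_i(kx,bx)\le4C,\qquad d_i(y,by)\le C.$$
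If $d_i(bx,by)\le D$, then $d_i(kx,y)\le6C$. If $d_i(x,y)\le D$, then $d_i(kby,bx)\le6C$. Both contradict minimality, by (4.2). So $i$ and $j=b^{-1}i$ lie in $I_0$, and $\|Y'\|_j\le C$.

Thus $Q$ is covered by $\overline{\operatorname{Stab}Y\cap\operatorname{Stab}Y'}$ and finitely many cosets of the groups $\bar S_j$ with $j\in I_0$ and $\|Y'\|_j\le C$. By B. H. Neumann's lemma on coverings by cosets, either we are done, or $Q\lesssim\bar S_j$ for such a $j$. Assume the latter.

Write $\mathfrak g_{P_j}(Y)=Y_1\times Y_2$ with $Y_1\subset F_j$, and put $Y^*=F_j\times Y_2$. This subcomplex is full. Indeed, it is $K_j$-invariant, and (P2) handles cones skew to $j$. For $m$ orthogonal to $j$, we have $\|Y^*\|_m\le\|Y\|_m$, and $K_m$ preserves $Y^*$ if it preserves $Y$. The subgroup of $S_j$ generated by $K_j$ and $S_j\cap\operatorname{Stab}Y$ is cocompact on $Y^*$. Hence
$$\operatorname{Stab}Y\cap\operatorname{Stab}P_j\lesssim\operatorname{Stab}Y^*\lesssim S_j.$$

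Let $x'=\mathfrak g_{P_j}(x)$. Obtain $x''\in Y^*$ from $x'$ by changing its $F_j$-coordinate to $\pi_jy$. By equality in (4.1), a geodesic from $x$ to $y$ passes through $x'$ and then $x''\ne x'$. So induction applies to $(Y,P_j)$ with the pair $(x,x')$, and to $(Y^*,Y')$ with the pair $(x'',y)$. The first application gives $Q\lesssim\overline{\operatorname{Stab}Y^*}$. The second then gives $Q\lesssim\overline{\operatorname{Stab}Y^*\cap\operatorname{Stab}Y'}$.

Since $\pi_j(Y')$ is finite, a finite-index subgroup of $\operatorname{Stab}Y^*\cap\operatorname{Stab}Y'$ lies in $S_j$ and fixes $\pi_jx$. Its orbit of $x'$ lies in $\mathfrak g_{P_j}(Y)$, within bounded distance of $Y$. As $Y$ is cocompact, this subgroup is virtually contained in $\operatorname{Stab}Y$. ∎

## 5. Cubulating the quotient

### Walls in $X$

A *wall* is a class of the equivalence relation on hyperplanes generated by having the same colour in some $U_i$. For a wall $W$, put
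$$\widehat W=\bigcup_{h\in W}\mathcal N(h)\ \cup\bigcup_{U_i\cap W\ne\emptyset}P_i.$$
This set is connected. Let $\Omega_W$ be its convex hull. Two walls are *adjacent* if they are equal, contain transverse hyperplanes, or meet a common $U_i$. Equivalently, $W'$ is adjacent to $W$ if a hyperplane of $W'$ crosses $\widehat W$.

Let $T_W$ be the incidence graph of the hyperplanes and colours in $W$, where each colour remembers its cone. A *chain* is a path without backtracking in $T_W$. We write it $\dots,i_1,h_1,i_2,h_2,\dots$, recording only the cone of each colour. Consecutive cones are distinct and share a hyperplane, so they are skew. For $h\in U_i$, let $\delta_i(z,h)$ be the distance from $\pi_iz$ to the carrier of $h$ in $F_i$.

**Lemma 5.1.** *Let $i_1,h_1,\dots,h_{t-1},i_t$ be a chain with $t\ge2$. If $z\in P_{i_t}$ or $\delta_{i_t}(z,h_{t-1})>2D$, then $d_{i_1}(z,P_{i_2})\le2D$. In particular $\delta_{i_1}(z,h_1)\le2D$.*

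*Proof.* Both $P_{i_{t-1}}$ and $P_{i_t}$ meet $\mathcal N(h_{t-1})$. So (P2) or (P3) gives $d_{i_{t-1}}(z,P_{i_t})\le2D$, and hence $\delta_{i_{t-1}}(z,h_{t-1})\le2D$. If $t>2$, then $\delta_{i_{t-1}}(z,h_{t-2})\ge L-2D>2D$, and we induct. ∎

In particular $\pi_{i_1}(P_{i_t})$ is bounded, so $i_t\ne i_1$. Therefore $T_W$ is a tree, and $W\cap U_i$ is empty or a single colour.

If the chain continues with $h_t$, the lemma applies to every $z\in\mathcal N(h_t)$. This shows $h_t\notin U_{i_1}^\perp$. Also $h_t\notin U_{i_1}$, since no chain returns to $i_1$. So $h_t$ does not cross $P_{i_1}$.

Call $h_0\in W$ *nearest* to $z$ if it minimises $d(z,\mathcal N(h_0))$.

**Lemma 5.2.** *Let $h_0\in W$ be nearest to $z$.*

*(a) For every chain $h_0,i,h_1$ we have $\delta_i(z,h_1)>L/3$.*

*(b) For $y\in\widehat W\setminus\mathcal N(h_0)$, there is $i$ with $h_0\in U_i$ such that $y\in P_i$ or $d_i(y,z)>L/4$.*

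*Proof.* If (a) fails, then $\delta_i(z,h_0)\ge2L/3$. Equality in (4.1) gives $d(z,\mathcal N(h_0))\ge d(z,P_i)+2L/3$. But $d(z,\mathcal N(h_1))\le d(z,P_i)+L/3$, a contradiction.

For (b), suppose $y$ lies in no $P_i$ with $h_0\in U_i$. Then it lies in the carrier or product region at the end of a chain starting $h_0,i,h_1$. By Lemma 5.1, $\delta_i(y,h_1)\le2D$. Now apply (a). ∎

**Lemma 5.3.**

*(a) If a hyperplane of $W$ crosses $P_m$, then $K_m$ preserves $W$. Otherwise $\|\widehat W\|_m\le C$. So $N[\Omega_W]$ preserves $W$, and $\Omega_W$ is full.*

*(b) Each vertex lies in $\Omega_W$ for finitely many $W$. So $\operatorname{Stab}W$ is cocompact on $\Omega_W$.*

*(c) If $W,W'$ are not adjacent, there are $h\in W$ and $h'\in W'$ such that $G_{\{h,h'\}}$ is a finite-index subgroup of $\operatorname{Stab}W\cap\operatorname{Stab}W'$.*

*Proof.* (a) The group $K_m$ preserves each colour of $U_m$ and each hyperplane of $U_m^\perp$. This proves the first statement. In the other case, every cone meeting $W$ is skew to $m$. Take $z\in P_m$ and $h_0$ nearest to $z$. Then $\|\mathcal N(h_0)\|_m\le D$. For $y$ and $i$ as in Lemma 5.2(b), (P2) or (P3) gives $d_m(y,P_i)\le2D$. So $d_m(y,\mathcal N(h_0))\le3D$, and $\widehat W$ has $d_m$-diameter at most $6D$.

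(b) Fix $z$. Suppose $z\in\Omega_W$, and let $h_0\in W$ be nearest to $z$. Let $a$ be a hyperplane separating $z$ from $\mathcal N(h_0)$. The halfspace of $a$ containing $z$ meets $\widehat W$. By Lemma 5.2(b) and (P1), it meets some $P_i$ with $h_0\in U_i$. So $a$ crosses $P_i$. It is not transverse to $h_0$, so $a\in U_i$.

Put $R=(D+1)\dim X$. Only finitely many $h_0$ have $d(z,\mathcal N(h_0))<R$. In the remaining case, the first $R$ hyperplanes crossed by a shortest path from $z$ to $\mathcal N(h_0)$ include pairwise disjoint $a_0,\dots,a_D$, in order from $z$, by Dilworth's theorem. Choose $i$ with $a_0,h_0\in U_i$. By convexity $U_i$ contains all of $a_0,\dots,a_D$, and these determine $i$. So there are finitely many possibilities for $i$, and $W$ is determined by a colour of $U_i$.

(c) Put $H=\operatorname{Stab}W\cap\operatorname{Stab}W'$. By (a), $\|\widehat W'\|_i\le C$ for every cone $i$ meeting $W$. Let $h_0,h_t\in W$ be nearest to $z,z'\in\widehat W'$ respectively, and join them by a chain $h_0,i_1,\dots,i_t,h_t$. Suppose $t\ge2$. Lemma 5.2(a) and Lemma 5.1 for the reversed chain give $\delta_{i_t}(z,h_{t-1})\le2D$. But $\delta_{i_t}(z',h_{t-1})>L/3$, contradicting $d_{i_t}(z,z')\le C$.

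So the hyperplanes nearest to points of $\widehat W'$ form an $H$-invariant set of diameter at most 2 in $T_W$. Hence $H$ fixes a hyperplane of $W$ or a cone $i$ meeting $W$. In the second case it preserves the finite set $\pi_i(\widehat W')$, so it has finite orbits on $U_i$. In both cases it virtually fixes some $h\in W$, and likewise some $h'\in W'$. Finally, $G_{\{h,h'\}}\le H$. ∎

### The complex $X'$

A *wall of $Z$* is the image $w$ of the set of edges dual to a wall $W$. These sets partition the edges of $Z$.

The parity with which a path from $x$ to $nx$ crosses $N\cdot W$ is independent of $x$, and defines a homomorphism $N\to\mathbb Z/2$. It vanishes on each $K_i$: take $x\in P_i$ and use Lemma 3.1(b). So $w$ is the edge boundary of a partition of the vertices of $Z$ into two *sides*.

The *support* of $w$ is the image of $\widehat W$. Call distinct walls of $Z$ *transverse* if they have adjacent lifts. Transverse walls have intersecting supports.

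If distinct $w,w'$ are not transverse, the support of each lies in one side of the other. The two remaining sides are disjoint, since their intersection is a proper subset of $Z$ with empty edge boundary.

For sides $\sigma,\tau$, write $\sigma<\tau$ if $\sigma\subset\tau$ and their walls are distinct and not transverse. This relation is transitive: if $\sigma<\tau<\upsilon$, the supports of the outer walls lie on opposite sides of the middle wall. We obtain a pocset with finite intervals, in which distinct walls fail to be nested exactly when they are transverse.

By Lemmas 4.4 and 5.3, families of pairwise transverse walls have bounded size and form finitely many $\bar G$-orbits. Sageev–Roller duality [Sa] now gives a finite-dimensional CAT(0) cube complex $X'$ with this pocset of halfspaces. A maximal cube is determined by its hyperplanes, so $\bar G$ acts cocompactly. Each vertex of $Z$ defines a vertex of $X'$. The distance in $X'$ between two such vertices is the number of walls separating them.

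**Lemma 5.4.** *The action of $\bar G$ on $X'$ is proper.*

*Proof.* Let $(x,y)$ be minimal, and let $\mathcal S$ be the set of hyperplanes separating $x$ from $y$. Let $m$ be the number of walls separating $\bar x$ from $\bar y$, and let $\Delta$ be the diameter of $F_U/K$. We prove
$$d(x,y)\le(1+\Delta)m.$$
This suffices, as $\bar G$ acts properly on $Z$.

If $W$ and $nW$ both meet $\mathcal S$, where $n\in N$, then $nW=W$ by Lemmas 4.3 and 5.3(a). So $m$ is the number of walls $W$ of $X$ with $|W\cap\mathcal S|$ odd.

Call $i$ *large* if $d_i(x,y)\ge L/2$. Suppose distinct $h,h'\in\mathcal S$ lie in one wall. A geodesic from $x$ to $y$ meets both carriers. By Lemma 5.1, the first cone of the chain from $h$ to $h'$ is large. Consequently at most $m$ members of $\mathcal S$ lie in no large $U_i$.

Let $i$ be large. Minimality and (4.1) give $d_i(x,y)=\min_{k\in K_i}d_i(kx,y)$. This number is at most $\Delta$ and exceeds $r'$. By Lemma 3.1(c), some colour $c\subset U_i$ has $|c\cap\mathcal S|$ odd and
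$$\delta_i(x,h),\ \delta_i(y,h)>3D\quad\text{for all }h\in c.\tag{5.1}$$
Let $W_i$ be the wall containing $c$. A hyperplane $h'\in W_i\setminus c$ does not cross $P_i$, and $\pi_i\mathcal N(h')$ lies within $2D$ of the carrier of some $h\in c$. If $h'\in\mathcal S$, its halfspace missing $P_i$ contains $x$ or $y$, and (P1) contradicts (5.1). So $W_i\cap\mathcal S=c\cap\mathcal S$, which has odd size.

Suppose $W_i=W_j$ for distinct large cones. Then some $h\in c$ lies in $U_j$, so the cones are skew. As $j$ is large, one of $x,y$, say $x$, has $d_j(x,P_i)>2D$. By (P3), $\delta_i(x,h)\le d_i(x,P_j)\le2D$, contradicting (5.1). Thus there are at most $m$ large cones. Each contains at most $\Delta$ members of $\mathcal S$. ∎

### End of the proof of Theorem 4.1

Let $A'$ be a paired set of hyperplanes of $X'$. Say that a paired set $A$ in $X$ *represents* $A'$ if the image of $G_A$ is a finite-index subgroup of $\bar G_{A'}$.

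Every disjoint pair $\{w,w'\}$ is represented. Choose lifts such that $\Omega_W\times\Omega_{W'}$ contains a minimal pair. The stabiliser of $w$ is the image of $\operatorname{Stab}W$, and similarly for $w'$. Now apply Lemmas 4.5 and 5.3.

If $A,B$ represent $A',B'$, then $A\cup nB$ represents $A'\cup B'$ for some $n\in N$. Indeed, copies $Y$ of $F_{A^\perp}$ and $Y'$ of $F_{B^\perp}$ are full and cocompact, with stabilisers commensurable with $G_A$ and $G_B$. Choose $n$ such that $Y\times nY'$ contains a minimal pair, and apply Lemma 4.5.

Every paired set is a union of disjoint pairs. So every increasing sequence of paired sets $A'_t$ is represented by an increasing sequence $A_t$. The groups $G_{A_t}$ stabilise. The descending groups $\bar G_{A'_t}$ therefore eventually contain a fixed subgroup with finite index, and they stabilise too. Any set of hyperplanes of $X'$ becomes a union of disjoint pairs after removing at most $\dim X'$ members. Hence $(\bar G,X')$ is Noetherian.

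Every class counted by the complexity of $(\bar G,X')$ is the image of a class counted for $(G,X)$. The infinite group $G_{A_0}$ contains $K$ with finite index, so it has finite image. The complexity has therefore decreased. ∎

## 6. Proof of (5)⇒(1)

**Proposition 6.1.** *If $(G,X)$ is Noetherian, then $G$ is residually finite.*

*Proof.* If every member of $\mathfrak F$ is finite, their sizes are bounded by Lemma 2.1(b). Then $X$ is hyperbolic, and Agol's theorem applies. Otherwise use Theorem 4.1 and induction on complexity. ∎

Let $(G,X)$ be Noetherian. For each hyperplane $h$, let $\Theta_h$ be an edge whose endpoints are the two halfspaces of $h$, with an oriented loop attached at each endpoint. Regard $X$ as a subcomplex of $\prod_h\Theta_h$. Form $X^\sharp$ by enlarging each cube $c$ to $\prod_{h\in\mathcal H(c)}\Theta_h$, keeping the other coordinates fixed. This replaces each vertex of each link by three pairwise nonadjacent vertices, and the links remain flag. So $X^\sharp$ is nonpositively curved, and $G$ acts geometrically on it.

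Collapsing $X$ shows that $\pi_1X^\sharp$ is a right-angled Artin group. It has a generator $s_{\mathfrak h}$ for each halfspace $\mathfrak h$. Distinct generators commute exactly when their hyperplanes are transverse. The group
$$G^+=\pi_1X^\sharp\rtimes G,\qquad gs_{\mathfrak h}g^{-1}=s_{g\mathfrak h},$$
acts geometrically on the universal cover $X^+$.

We claim that $(G^+,X^+)$ is Noetherian. Label oriented edges of $X^+$ by the corresponding oriented edges of the graphs $\Theta_h$. Call $h$ the *type* of such an edge. Two edges at a vertex span a square exactly when their types are transverse.

Let $E\ni x$ be finite and convex, and let $A$ be its set of types. An edge at $x$ with type in $A^\perp$ can be moved across $E$ square by square, so its hyperplane lies in $\mathcal H(E)^\perp$. Repeating this with parallel copies of $E$ shows that $E_x^\perp$ consists of the endpoints of paths from $x$ with all types in $A^\perp$. By Lemma 2.2,
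$$G^+_E=\{g: gx\in E_x^\perp\text{ and the image of }g\text{ in }G\text{ lies in }G_A\}.$$
This depends only on $A^\perp$ and $G_A$. Both stabilise as $E$ increases, by Lemma 2.1(c). The claim follows.

So $G^+$ is residually finite. Choose a homomorphism $q$ to a finite group that kills none of the following nontrivial elements. They form finitely many conjugacy classes.

- Nontrivial elements of $G$ stabilising a cube of $X$.
- The elements $s_{\mathfrak h}s_{\mathfrak k}^{-1}$, for distinct halfspaces whose hyperplanes have intersecting carriers.
- The commutators $[s_{\mathfrak h},s_{\mathfrak k}]$, for disjoint hyperplanes with intersecting carriers.

The group $G'=G\cap\ker q$ acts freely on $X$, and the labelling $\mathfrak h\mapsto q(s_{\mathfrak h})$ is $G'$-invariant. By the second item, hyperplanes of $X/G'$ are two-sided and neither self-intersect nor self-osculate. Transverse hyperplanes have commuting labels, so the third item excludes inter-osculation. Thus $X/G'$ is special, and Theorem A is proved. ∎

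## 7. Proofs of Theorems B and C

**Lemma 7.1.** *Let $S$ act geometrically on a product $F\times F'$ of CAT(0) cube complexes, preserving the factors. If the kernel of its action on $F$ is cocompact on $F'$, then $S$ is reducible.*

*Proof.* This kernel has discrete cocompact image $\Pi\le\operatorname{Aut}F'$, normalised by $S$. An element of $S$ fixing a large enough ball of $F'$ commutes on $F'$ with a finite generating set of $\Pi$, by discreteness. It then fixes all of $F'$, by cocompactness. So the kernel on $F'$ has finite index in the stabiliser of a vertex of $F'$, which is cocompact on $F$. ∎

**Proof of Theorem C.** (a) Virtual specialness gives reducibility by Lemma 2.1(a). Conversely, let $E_n$ be increasing, finite and convex. By local finiteness, $\mathcal H(E_n)^\perp$ stabilises at some $U$. By reducibility, $G_{U^\perp}$ then has finite index in $G_{E_n}$ for large $n$. So the action is Noetherian.

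(b) Consider a product region $F\times F'$. The stabiliser of a vertex of either factor acts geometrically on the other. By the hypothesis and the Tits alternative [SW], one factor, say $F$, has polynomial growth.

A compactly generated totally disconnected locally compact group of polynomial growth has a compact open normal subgroup [Tr, Lo]. Applying this to $\operatorname{Aut}F$ shows that the stabiliser $H$ of a vertex of $F$ has orbits of uniformly bounded size on $F$. As $H$ is finitely generated, it acts on $F$ through a finite group. Lemma 7.1 and (a) now apply.

Finally, suppose $X$ covers a compact special complex with group $\Pi$. Lemma 2.1 gives a factor system. A convex product of two complexes of exponential growth would give a closed $U$ with both $\Pi_U$ and $\Pi_{U^\perp}$ of exponential growth. These groups commute and intersect trivially. By [SW], $\Pi$ would contain $\mathbb F_2\times\mathbb F_2$. ∎

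**Proof of Theorem B.** Assume finite stature. Let $G=\pi_1M$ act on the universal cover $X$. Call the hyperplanes corresponding to edges of the Bass–Serre tree *vertical*. By Lemma 2.3, the groups $G_\tau$, for sets $\tau$ of vertical hyperplanes, satisfy the descending chain condition.

For convex $E$, let $\nu(E)$ count the maps $E\to M$ obtained by transporting $E$ to a parallel copy and projecting. This is the number of $G_E$-orbits of vertices of $E^\perp$. By (2.2), the corresponding count within a single vertex space has a uniform bound $\nu_0$.

A *core* is a set $U=\tau^\perp$, where $\tau$ is a finite nonempty set of vertical hyperplanes. The vertical hyperplanes in $U^\perp$ form a subtree $\tau(U)$. Its vertices are the vertex spaces containing copies of $F_U$. By the chain condition, $G_{\tau(U)}$ is cocompact on $F_U$. By gate projection, it preserves a copy in each of these vertex spaces.

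The maps to $M$ from the preserved copies factor through the finite complex $F_U/G_{\tau(U)}$, so there are finitely many of them. Using $\nu_0$, we get $\nu(F_U)<\infty$. Also, descending chains of cores stabilise. Indeed, the groups $G_{\tau(U)}$ stabilise, and each has finitely many orbits on its core.

We next show that there are finitely many orbits of cores. A *child* of $U$ is a core $U\cap e^\perp\ne U$, where $e$ is a vertical hyperplane adjacent to $\tau(U)$. There are finitely many orbits of copies of $F_U$. Fix one copy, in a vertex space $X_v$ with stabiliser $G_v$. Attach cylinders to $X_v$ along its $G_v$-translates and along the adjacent edge spaces.

The group $G_v$ acts geometrically on the resulting CAT(0) cube complex. Its hyperplane stabilisers act cocompactly on convex subcomplexes of $X_v$, so they are separable [HW1, Ha]. Thus Lemma 2.1(b) applies. For $e$ adjacent to $v$, the sets $U\cap e^\perp$ are closed in this complex, so they form finitely many orbits.

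Each core therefore has finitely many orbits of children. Every core is equal to, or descends from, some $e^\perp$. König's lemma now gives finitely many orbits of cores. So $\nu(F_U)\le\nu_1$ for some $\nu_1\ge1$ and all cores $U$.

It follows that $\nu(E)\le\nu_0\nu_1$ whenever $E$ lies in a vertex space. To see this, take finitely many copies of $E$, not all in one vertex space. Let $\tau$ be the set of vertical hyperplanes separating two of them. Then $E$ is parallel to a subcomplex of $F_{\tau^\perp}$, which has a copy in each vertex space concerned. This gives the bound. As after (2.2), only finitely many pairs $(G_E,E_x^\perp)$ arise from such $E$ containing a given vertex $x$.

Now let $E_n\ni x$ be increasing, finite and convex. If they all lie in a vertex space, then $G_{E_n}$ stabilises by the preceding paragraph. Otherwise $F_n=(E_n)^\perp_x$ lies in a vertex space for large $n$. Applying that paragraph to $F_n$ shows that $\mathcal H(F_n)$ stabilises at a closed set $U$, and that $G_U$ is cocompact on $F_{U^\perp}$.

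Since $G_{E_n}$ is cocompact on $F_U$, the group $\operatorname{Stab}(U)$ is cocompact on $P_U$. By Lemma 7.1, $G_{U^\perp}$ has finite index in $G_{E_n}$ for large $n$, so $G_{E_n}$ stabilises. Thus $(G,X)$ is Noetherian, and Theorem A applies. ∎
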